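\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\Af}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Ga}{\mathbf G_a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\oM}{\overline M}
\newcommand{\hB}{\hat B}
\newcommand{\hN}{\hat N}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\newcommand{\ts}{\medskip\noindent{\bf Proof.}\ }

\begin{document}

\title[Marked del Pezzo surfaces of degree one]
{The Chow groups of the moduli space of marked del Pezzo surfaces of degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of marked del Pezzo surfaces of degree one has a
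smooth log canonical compactification with simple normal crossing boundary. We
obtain it from a cover of Miranda's quotient by explicit blow ups and
contractions, and we determine its integral Chow groups and its canonical class.
Unlike the Chow ring of the space of marked cubic surfaces, its Chow ring is not
generated by divisors.
\end{abstract}

\maketitle

Colombo and van Geemen \cite{CvG} showed that the Chow groups of Naruki's
compactification of the moduli space of marked cubic surfaces are free of ranks
$1,61,147,61,1$. They also found its canonical class and the action of $W(E_6)$ on
these groups. Hacking, Keel and Tevelev \cite{HKT} identified Naruki's variety as
a log canonical compactification. They proved that in every degree $d\geq2$ the
moduli space of marked del Pezzo surfaces has such a compactification, which is
smooth with simple normal crossing boundary. For cubic surfaces, Schock \cite{S1}
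gave a presentation of the Chow ring with the boundary divisors as generators, like
Keel's for $\oM_{0,n}$ \cite{Ke}. His thesis \cite{S2} also treats the intersection
theory in degree two.

This leaves degree one, where the moduli space $Y$ has dimension eight and the group
is $W(E_8)$. For unmarked surfaces several compactifications are known
\cite{Mi,HL,OSS,AB}, and Bunnett \cite{Bu} has computed the intersection Betti
numbers of two of them. As far as we know, the log canonical compactification $X$ of
$Y$ had not been described. We construct it and show that it is smooth, with free
Chow groups of ranks
$$
1,\quad 80218,\quad 4644026,\quad 41374434,\quad 84870250,\quad
41374434,\quad 4644026,\quad 80218,\quad 1 .
$$
Theorem \ref{main} also gives generators and relations for these groups and the
canonical class. It shows too that a presentation by divisors is impossible in
degree one.

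In section \ref{secN} we construct a first compactification $N$. It is based on
Miranda's quotient \cite{Mi}, on a weighted blow up due to Odaka, Spotti and Sun
\cite{OSS}, and on Kirwan's method \cite{Ki}. In section \ref{secX} we blow up $N$
following De Concini and Procesi \cite{DP}, and then contract two families of
divisors to get $X$. The main theorem is in section \ref{secChow}. Its proof uses the
description of the boundary strata in section \ref{secStrata} and the count in
section \ref{secRanks}, whose data are tabulated at the end. The use of anticanonical
curves to describe strata by toric arrangements goes back to Looijenga \cite{L1,L2},
see also Bergvall \cite{Be}.

Two things are not done here. We determine the $W(E_8)$-representation only for
divisors and, dually, for curves. We also do not interpret $X$ as a moduli space of
stable pairs. We work over $\CC$.

\section{The marked moduli space}\label{secN}

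\subsection{Markings.}
Let $L=\ZZ H\oplus\ZZ E_1\oplus\dots\oplus\ZZ E_8$ be the Picard lattice of the plane
blown up in eight points, and let $K=-3H+\sum E_i$. Then $\Lambda=K^\perp$ is the root
lattice of $E_8$, with Weyl group $W$. We write $ijk$ for the root $H-E_i-E_j-E_k$.

A subsystem $R$ is the set of roots in a sublattice of $\Lambda$, and $\fh_R$ is its
complex reflection representation. We say that $R$ has type $A$ if all its components
are $A_k$'s, that is, if it contains no $D_4$. For $k\neq7$ the $A_k$'s form one
$W$-orbit. The $A_7$'s and the $2A_3$'s each form two orbits. A prime denotes the
orbit whose members span primitive sublattices, a double prime the other one.

Let $S$ be a del Pezzo surface of degree one with at most rational double points, and
$\tilde S$ its minimal resolution. The $(-2)$-curves generate a root system $R(S)$. A
marking is an isometry $L\cong\Pic\tilde S$ respecting $K$, taken modulo the Weyl group
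of $R(S)$. It makes $R(S)$ a subsystem of $\Lambda$. The smooth marked surfaces form
the variety $Y$ of eight points in general position in $\PP^2$, modulo $PGL_3$.

\subsection{Periods.}
The reducible members of the anticanonical pencil of $\tilde S$ correspond to the
components $I$ of $R(S)$. Let $D$ be the member belonging to a component $I=A_k$, or an
irreducible member, in which case we put $I=\emptyset$ and $k=0$. In Kodaira's notation
$D$ is smooth, or a cycle ${\rm I}_{k+1}$, or of type II, III, IV (for $k=0,1,2$). We
fix an ordered set of simple roots of $I$ and choose the marking so that these are the
$(-2)$-curves in $D$. For $k\geq2$ this orients the cycle. Restriction to $D$ defines
the period
$$
\phi:\ I^\perp\longrightarrow \Pic^0(D),\qquad I^\perp\subset\Lambda .
$$

\subsection{Proposition.}\label{period}
The system $R(S)$ is the union of $I$ and the roots in $\ker\phi$. For fixed $I$, the
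period identifies the isomorphism classes of marked pairs $(S,D)$ with:
\begin{enumerate}
\item the isomorphism classes of elliptic curves $E$ with a $\phi\in\Hom(\Lambda,E)$,
for smooth $D$;
\item $\Hom(I^\perp,\Gm)/\pm1$ for cycles with $k\leq1$, and $\Hom(I^\perp,\Gm)$ for
cycles with $k\geq2$;
\item $\Hom(I^\perp,\Ga)/\Gm$ for the types II, III, IV.
\end{enumerate}
For $k\geq3$ the automorphism group of the marked surface is dual to the torsion of
$\Lambda/\ZZ I$. Thus it has order $2$ for $A_7''$, order $3$ for $A_8$, and is trivial
otherwise.

\ts
The first statement follows from Riemann--Roch and restriction to $D$. For cycles the
rest is the Torelli theorem and the surjectivity of the period map of Gross, Hacking
and Keel \cite[Theorem 1.8, Proposition 2.9]{GHK}. Their condition on cones is
automatic because $D^2>0$, and every orbit of $A_k$'s occurs by Du Val's
classification.

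The other cases are classical. We may take $I=\emptyset$, $\langle123\rangle$ or
$\langle123,456\rangle$, and choose the marking so that all $(-2)$-curves are positive
roots. Then $\tilde S$ is the blow up of eight smooth points, possibly infinitely near,
of a plane cubic isomorphic to $D$. So the pair is determined by $D$ and the
restriction map $L\to\Pic D$, and every homomorphism with the right multidegrees
occurs. Two of these agree on $I^\perp$ exactly when they differ by an automorphism of
$D$ that is a translation on each component. It remains to divide by the action of the
other automorphisms on $\Pic^0(D)$.
\qed

\subsection{Weierstrass models.}\label{weier}
The surfaces $S$ are sextics $y^2=x^3+g_4(s,t)x+g_6(s,t)$ in $\PP(1,1,2,3)$, and the
isomorphisms between them are given by $GL_2$ acting on $(s,t)$. By \cite{Mi}, a pair
$(g_4,g_6)$ is stable if its vanishing orders are nowhere $\geq(2,3)$, and semistable if
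they are nowhere $\geq(3,4)$. So the stable surfaces are those with $R(S)$ of type $A$.
The other closed semistable orbits are those of $y^2=\gamma(x,st)$, where $\gamma$ is a
monic binary cubic which is not a cube. All semistable surfaces have only rational
double points, except those in the closed orbit $O$ of $y^2=x^3+stx^2$.

The stabilizer of this last surface is $O(2)$, and a Luna slice to $O$ is
$$
y^2=x^3+stx^2+P_4x+P_6,\qquad P_4=as^4+bt^4,\quad P_6\ \text{any sextic}.
$$
As in \cite[\S5.3]{OSS} (see also \cite[\S3]{Bu}), we blow up $O$ with weight $1$ on
$P_4$ and weight $2$ on $P_6$. On the blow up of the slice, as a stack, the family
becomes
\begin{equation}\label{family}
y^2=\epsilon x^3+stx^2+P_4x+P_6,\qquad
(\epsilon,P_4,P_6)\sim(\lambda^{-1}\epsilon,\lambda P_4,\lambda^2P_6).
\end{equation}
We remove the strict transform of the set of points whose orbit closure contains $O$. In
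the slice these are the points with $(P_4,P_6)$ in the nullcone of $O(2)$, which means
that $s^5$ or $t^5$ divides
$$
f=P_4^2-4stP_6 .
$$
What remains is a smooth stack $\cM$. The invariants in the Rees algebra give a good
quotient of $\cM$, which is projective over Miranda's quotient.

A surface with $\epsilon=0$ has the singularity $\frac14(1,1)$ at $(0:0:1:0)$, and
$\epsilon$ is the parameter of its $\QQ$-Gorenstein smoothing. Completing the square in
$x$ gives the other singularities. An $m$-fold root of $f$ gives $A_{m-1}$ if $st\neq0$.
If $st=0$ it gives $2A_1$, $A_3$, $D_4$ for $m=2,3,4$.

\subsection{The marked cover.}\label{cover}
The family over $\cM$ induces versal deformations of the rational double points of each
surface, simultaneously. For $\epsilon\neq0$ this holds because there are no local to
global obstructions \cite[Proposition 3.1]{HP}. For $\epsilon=0$ it already holds within
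the divisor $\epsilon=0$. Indeed, over an $m$-fold root of $f$ the first order
deformations are spanned by the functions on $\PP^1$ modulo the $(m-1)$-st power of the
maximal ideal, together with $x$ if $st=0$. The sextics $P_6$ give the former, since
$\sum(m-1)\leq7$, and $s^4x$, $t^4x$ give the latter.

The markings form a $W$-torsor over the locus of smooth surfaces. Let $\cN$ be the
normalization of $\cM$ in it. Near a surface whose rational double points have root
system $R$, the monodromy is the Picard--Lefschetz action of $W(R)$. The loop around
$\epsilon=0$ acts trivially, because the Milnor fibre of $\frac14(1,1)$ is a rational
homology ball. The deformation space of the double points is $\fh_R/W(R)$ \cite{Br}.
Hence $\cN$ is locally smooth over $\fh_R$, and near $\epsilon=0$ it is smooth over
$\fh_R\times\Af^1_\epsilon$. The complement of $Y$ is the preimage of the mirrors and of
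$\epsilon=0$.

At each point of $\cN$ the system $R$ is a subsystem of $\Lambda$, so the mirrors are
labelled by roots of $\Lambda$. The points with $\epsilon\neq0$ are marked surfaces.

\subsection{The divisors of type $D_8$.}\label{D8}
Let $\epsilon=0$ and let $f$ be general. The minimal resolution is a conic bundle over
the $(s:t)$-line with eight singular fibres $C_i^++C_i^-$. The $(-4)$-curve
$C=\{y^2=st\}$ is a bisection. Parametrize it by $(s:t:y)=(\xi^2:\eta^2:\xi\eta)$ and put
$z=\xi/\eta$. Then $C_i^\pm$ meets $C$ in a point $\pm z_i$, and $O(2)$ acts faithfully on
$C$ by $z\mapsto\mu z^{\pm1}$.

Put $v_i=(C_i^+-C_i^-)/2$. The classes $\pm v_i\pm v_j$ are integral and orthogonal to $C$
and to the canonical class, so they give a $D_8$ on a nearby smooth surface. The stabilizer
in $W$ of a $D_8\subset\Lambda$ is $W(D_8)$. So a marking which takes a given $D_8$ to this
one amounts to a choice of the order and signs of the $z_i$, with the parity of the signs
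prescribed. The choices of one parity form a fibre of the map
$$
(\PP^1)^8\longrightarrow\PP(1^2,2^7),\qquad
a=\prod\eta_i,\quad b=\pm\prod\xi_i,\quad f=\prod(\eta_i^2s-\xi_i^2t).
$$
By connectedness, one sign of $b$ gives the prescribed parity for all general $f$. This map
is finite and $O(2)$-equivariant, and the divisor $\epsilon=0$ of $\cN$ is smooth. So this
divisor is a disjoint union of $135$ components, one for each $D_8$, and each is
$$
\bigl[\,\{z\in(\PP^1)^8:\ \text{at most four $z_i$ are $0$ and at most four are $\infty$}\}
\,/\,O(2)\,\bigr].
$$
Its mirrors are $z_i=\pm z_j$. The stable points are those with at most three $z_i$ at each
of $0,\infty$. Such a point has a nontrivial stabilizer only if all $z_i$ agree up to sign.
Then $R=A_7$ and the stabilizer has order two.

\subsection{The divisors of type $2D_4$.}\label{2D4}
The closed points of $\cN$ with infinite stabilizer are the marked surfaces
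$y^2=\gamma(x,st)$ where $\gamma$ has three distinct roots. One root is $\infty$ if
$\epsilon=0$. They have $R=2D_4$. Their stabilizer is
$\Gm=\{{\rm diag}(\mu,\mu^{-1})\}$, since any other automorphism acts nontrivially on the
Dynkin diagram. This group has weights $\pm(2,4,4,6)$ on the deformations of the two
singular points. So a slice is $\fh_{D_4}\times\fh_{D_4}\times\Af^1$, with weights $1,-1,0$.
The good quotient of $\cN$ is therefore locally the product of a curve and the cone over
$\PP^3\times\PP^3$.

For each of the $1575$ systems $2D_4$ this curve is a $\PP^1$. In fact, a marking orders the
roots of $\gamma$, which correspond to the legs of a $D_4$. The stabilizer of $2D_4$ in $W$
has order $12$ modulo $W(2D_4)$ and induces all permutations of the legs. The general surface
has two automorphisms modulo $\Gm$. So the cross ratio of the roots and $\infty$ identifies
the curve with $\oM_{0,4}$, whose three boundary points have $\epsilon=0$.

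Let $N$ be the blow up of the good quotient of $\cN$ along these curves. It is smooth along
the exceptional divisors. These are $\PP^3\times\PP^3$-bundles, and the labelled mirrors
trivialize them, so each is $\PP(\fh_{D_4})\times\PP(\fh_{D_4})\times\oM_{0,4}$. We call the
divisors of types $D_8$ and $2D_4$ the cusp divisors of $N$. Their complement $N^\circ$
parametrizes the marked surfaces with $R(S)$ of type $A$.

\subsection{Proposition.}\label{local}
The variety $N$ is projective. For $p\in N$, the roots whose mirrors contain $p$ form a
subsystem $R=R(p)$ of type $A$. An analytic neighbourhood of $p$ is open in
$(\fh_R\times\CC^{8-\rk R})/\Gamma$, and the cusp divisors through $p$ are coordinate
hyperplanes of the second factor. The group $\Gamma$ is trivial except in these cases:
\begin{enumerate}
\item $R=A_8$, and $\Gamma=\mu_3$ acts by scalars;
\item $R\supset A_7''$, and $\Gamma=\mu_2$ acts by $-1$ on $\fh_{A_7}$ and trivially on the
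remaining line;
\item $R=A_7'$, the point $p$ lies on a divisor of type $D_8$, and $\Gamma=\{\pm1\}$.
\end{enumerate}

\ts
Only the statement on $\Gamma$ remains to be proved. The groups are given by \ref{period},
\ref{D8} and \ref{2D4}, except for surfaces with only $A_1$ and $A_2$ points. For those, the
coordinates in \ref{nodal} and \ref{cuspidal} below show that $\Gamma$ is trivial. In
particular $\Gamma$ always acts faithfully. It preserves each mirror, so it acts by scalars on
each $\fh_{A_k}$. In case (2) it is the stabilizer of the general point of the curve
$R\supset A_7''$, so it fixes that curve. In case (3) the involution $z\mapsto1/z$ acts by $-1$
on the tangent space $\fh_{A_7}$ of the divisor. It does not fix the curve $R\supset A_7'$,
whose general point has trivial stabilizer.
\qed

\medskip
We write $N_R$ for the closed set $\{p:R(p)\supset R\}$. A stratum of $N$ is a connected
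component of a locus on which $R(p)$ and the set of cusp divisors through $p$ are constant.

\section{The log canonical variety}\label{secX}

\subsection{The blow ups.}\label{blowups}
We blow up the points $N_{A_8}$, and then the strict transforms of the
$N_{A_7},N_{A_6},\dots,N_{A_2}$ in this order. This is done on the orbifold, that is, in the
charts of \ref{local} before dividing by $\Gamma$. Let $\hN$ be the resulting variety. In each
chart we get a product of minimal wonderful models of braid arrangements \cite{DP}. So the
boundary has normal crossings there, and the fibre over $p$ is $\prod\oM_{0,k+2}$, with one
factor for each component $A_k$ of $R(p)$. The group $\Gamma$ acts trivially on this fibre, and
the labelled mirrors trivialize the bundle of fibres over each stratum of $N$.

For each subsystem $\Theta$ of type $A_k$, $2D_4$ or $D_8$ we get a boundary divisor $B_\Theta$.
It is irreducible by \ref{period}, \ref{D8} and \ref{2D4}. In cases (1) and (2) of \ref{local},
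the group $\Gamma$ now acts by reflections in $B_{A_8}$ or $B_{A_7''}$, so the quotient is smooth.
Thus $\hN$ is smooth with simple normal crossing boundary, except along the varieties
$B_{A_7'}\cap B_{D_8}\cong\oM_{0,9}$. There it has the transversal singularity $\CC^2/\pm1$.

\subsection{Units.}\label{units}
Eight points are in general position outside $56+28+8=92$ irreducible hypersurfaces of
$(\PP^2)^8$, given by lines, conics and singular cubics. So $\mathcal O^*(Y)/\CC^*$ has rank
$92-8=84$. A unit is determined up to a constant by its orders $n_\alpha$ along the $120$
mirrors. The permutation representation on the mirrors is ${\bf1}\oplus{\bf35}\oplus{\bf84}$,
where the first two summands consist of the values of quadratic forms on $\Lambda$. Hence, as
in \cite{HKT}, the vectors $(n_\alpha)$ span
$$
{\bf84}=\Bigl\{(n_\alpha):\ \sum n_\alpha\kappa(\alpha)=0\ \text{for all quadratic forms }
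\kappa\Bigr\}.
$$
The order of the unit along $B_{A_k}$ is $\frac1m\sum n_\alpha$, summed over the mirrors of
$A_k$. Here $m=2$ for $A_7''$, $m=3$ for $A_8$, and $m=1$ otherwise.

There are $28,56,28,8$ mirrors with $d=|\alpha\cdot H|=0,1,2,3$. Those with $d=0$ form an $A_7'$.
It lies in one $A_8$, given by $d=0,3$, and in one $D_8$, given by $d=0,2$. The $A_6$ on
$E_1,\dots,E_7$ lies in this $A_8$ and in one $A_7''$, which has seven more mirrors, all with
$d=2$. Put
$$
n_\alpha=4,\ -1,\ -4,\ 7\qquad\text{for}\quad d=0,\ 1,\ 2,\ 3 .
$$
Then $\sum n_\alpha=\sum n_\alpha d^2=0$, so by $S_8$-symmetry this vector lies in ${\bf84}$.
Let $\theta$ be the corresponding element of $(\mathcal O^*(Y)/\CC^*)\otimes\QQ$. The $n_\alpha$
sum to zero on both orbits of $W(D_8)$. So the product of the $W(D_8)$-translates of $\theta$
is trivial, and $\theta$ has order zero along $B_{D_8}$. Its orders are thus
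\begin{equation}\label{orders}
\begin{array}{c|ccccc}
\Theta&A_7'&A_8&D_8&A_6&A_7''\\ \hline
\ord_{B_\Theta}\theta&112&56&0&84&28
\end{array}
\end{equation}

\subsection{The contraction of $B_{A_7'}$.}\label{con7}
We use the criterion of Fujiki and Nakano \cite{FN}. If a smooth divisor in a complex manifold
is a $\PP^1$-bundle and has degree $-1$ on its fibres, then it is the exceptional divisor of the
blow up of a manifold along the base of the bundle. Suppose that it is a component of a simple
normal crossing boundary, and that the other components cut out on it two disjoint sections and
the preimage of a divisor in the base. Then the boundary still has simple normal crossings after
the contraction. Indeed, the two components giving sections now meet transversally along the
centre, and the others are pulled back from divisors transversal to it.

The curve $N_{A_7'}$ consists of a $\Gm$, one point $N_{A_8}$ and one point on $B_{D_8}$. So
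$B_{A_7'}=\oM_{0,9}\times\PP^1$. A general fibre $\ell=\{{\rm pt}\}\times\PP^1$ meets no other
boundary divisors than $B_{A_8}$ and $B_{D_8}$, and $B_{A_8}\cdot\ell=1$. Intersecting $\ell$ with
the divisor of $\theta$ gives $112\,B_{A_7'}\cdot\ell+56=0$, so $B_{A_7'}\cdot\ell=-\frac12$.

Now blow up the singular locus of $\hN$. Each exceptional divisor $B_*$ is a $\PP^1$-bundle over
$\oM_{0,9}$ and has degree $-2$ on its fibres. The strict transform of $B_{A_7'}$ has degree
$-\frac12-\frac12=-1$ on $\ell$, so we can contract it to $\oM_{0,9}$. After that $B_*$ has degree
$-1$ on its fibres, and we contract it too. The divisors for different $A_7'$ are disjoint, and we
do this for all of them.

\subsection{The contraction of $B_{A_6}$.}\label{con6}
In $\hN$ we have $B_{A_6}=\oM_{0,8}\times Z$, where $Z$ is the surface $N_{A_6}$ blown up in its
point $N_{A_8}$. An $A_6$ lies in one $A_8$, two $A_7'$, one $A_7''$ and two $D_8$. So $Z$ is the
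union of the torus $\Hom(A_6^\perp,\Gm)$ and a cycle of six rational curves, cut out by divisors of
types
$$
A_8,\quad A_7',\quad D_8,\quad A_7'',\quad D_8,\quad A_7' .
$$
There is one more boundary curve, cut out by the unique mirror orthogonal to $A_6$. It is smooth
and rational. It meets the curves of types $A_8$ and $A_7''$ once each and misses the others.

After \ref{con7} the divisor is $\oM_{0,8}\times Z'$, where the smooth surface $Z'$ is the torus
together with a cycle of four rational curves. So $Z'$ has Picard number two. The two curves of
type $D_8$ and the mirror are pairwise disjoint, hence all three have square zero. They are
therefore fibres of a $\PP^1$-bundle $Z'\to\oM_{0,4}$, and the curves of types $A_8$ and $A_7''$ are
disjoint sections. For a general fibre $\ell$, the orders \eqref{orders} give
$84\,B_{A_6}\cdot\ell+56+28=0$. So $B_{A_6}\cdot\ell=-1$, and we contract the pairwise disjoint
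divisors $B_{A_6}$ to $\oM_{0,8}\times\oM_{0,4}$.

We call the result $X$. It is a compact Moishezon manifold on which $W$ acts, and $B=X\setminus Y$
has simple normal crossings. The strata of $X$ are the connected components of the loci on which
the set of boundary divisors through a point is constant.

\section{The Chow groups}\label{secChow}

\subsection{}\label{elem}
We write $\hB_\Theta$ for the sum of the divisors in the $W$-orbit of $B_\Theta$. We call a variety
$U$ \emph{elementary} if it has the following two properties.
\begin{itemize}
\item[(a)] $U$ is isomorphic to an open subset of $T\setminus\{h=0\}$, where $T$ is a torus and $h$
is a Laurent polynomial whose Newton polytope has dimension $\dim T$.
\item[(b)] $U$ is obtained from an affine space by removing hypersurfaces one after another. Each of
them, within what remains at that stage, is a disjoint union of open subsets of affine spaces.
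\end{itemize}
We prove in section \ref{secStrata} that all strata of $X$ are elementary.

\subsection{Theorem.}\label{main}
\begin{enumerate}
\item The variety $X$ is smooth and projective, $B$ has simple normal crossings, and $K_X+B$ is
ample. Thus $X$ is the log canonical compactification of $Y$. The components of $B$ are the $80302$
divisors $B_\Theta$ with $\Theta$ of type $A_1$, $A_2$, $A_3$, $A_4$, $A_5$, $A_7''$, $A_8$, $2D_4$
or $D_8$.

\item The cycle map $A^*(X)\to H^*(X,\ZZ)$ is an isomorphism. The groups $A^i(X)$ and $A^{8-i}(X)$
are free, of rank
$$
1,\quad 80218,\quad 4644026,\quad 41374434,\quad 84870250\qquad(i=0,1,2,3,4).
$$

\item The group $A_k(X)$ is the free abelian group on the closures of the $k$-dimensional strata,
modulo the divisors of units on the $(k+1)$-dimensional strata.

\item The representation $A^1(X)_\QQ$ is the permutation representation on the $B_\Theta$ modulo one
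copy of ${\bf84}$. The nine classes $\hB_\Theta$ are a basis of its invariants, and
\begin{align*}
30K_X={}&-\hB_{A_1}+27\hB_{A_2}+54\hB_{A_3}+80\hB_{A_4}+105\hB_{A_5}\\
&+61\hB_{A_7''}+38\hB_{A_8}+78\hB_{2D_4}+16\hB_{D_8}.
\end{align*}

\item The ring $A^*(X)_\QQ$ is not generated by divisors. The products of divisors span a subspace
of codimension at least $11200$ in $A^4(X)_\QQ$.
\end{enumerate}

\ts
For (1) we must show that $K_X+B$ is ample. Let $U$ be a stratum of positive dimension, and put
$\partial U=\overline U\setminus U$. By adjunction $K_X+B$ restricts to
$K_{\overline U}+\partial U$. Take $T$ and $h$ as in \ref{elem}(a), and let $\omega_T$ be the invariant
volume form. Choose a character $\chi$ in the interior of the Newton polytope of some power $h^j$.

Along a component of $\partial U$ the form $\omega_T$ has at most a simple pole, and it has one only
if the valuation is that of a toric divisor. In that case $\chi/h^j$ vanishes along the component, by
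the choice of $\chi$. So for large $r$, the section $\chi h^{-j}\omega_T^{r}$ of
$r(K_{\overline U}+\partial U)$ vanishes exactly on $\partial U$.

Now let $V\subset X$ be a subvariety of positive dimension, and let $U$ be the stratum containing its
general point. As $U$ is quasi-affine, $V$ meets $\partial U$. Hence a multiple of $(K_X+B)\cdot V$ is
represented by a nonzero effective cycle. By induction on the dimension,
$(K_X+B)^{\dim V}\cdot V>0$. The Nakai--Moishezon criterion for algebraic spaces
\cite[Theorem 3.11]{Ko} shows that $K_X+B$ is ample. (Keel and McKernan \cite{KM} use an induction of
this kind on $\oM_{0,n}$.)

The strata of $X$, and their products in $X\times X$, are open subsets of affine spaces. By excision,
their closures generate $A_*(X)$ and $A_*(X\times X)$. In particular the diagonal is a sum of products
of cycles. By \cite[Theorem 2.1]{ES} this implies that $A^*(X)$ is free and that the cycle map is an
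isomorphism. The ranks are computed in section \ref{secRanks}. This gives (2).

For (3) we use the localization sequence of higher Chow groups \cite{Bl}. For $j\geq2$ we have
$CH^j(\Af^n,1)=0$. If $U'$ is smooth of dimension $n$ and $Z\subset U'$ is a hypersurface as in
\ref{elem}(b), there is an exact sequence
$$
CH^j(U',1)\longrightarrow CH^j(U'\setminus Z,1)\longrightarrow A_{n-j}(Z)=0\qquad(j\geq2).
$$
So $CH^j(U,1)=0$ for all strata $U$ and all $j\geq2$. Let $X_n$ be the union of the strata of dimension
at most $n$. Then $A_k(X_k)$ is free on the $k$-dimensional strata, and for $n>k$ the sequence
$$
\bigoplus_{\dim U=n}CH^{n-k}(U,1)\longrightarrow A_k(X_{n-1})\longrightarrow A_k(X_n)\longrightarrow0
$$
is exact. For $n=k+1$ the first map sends a unit to its divisor. For $n>k+1$ its source is zero. This
proves (3).

The first assertions of (4) follow from (3) and \ref{units}. As $Y$ is open in $\Af^8$, it has a nowhere
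vanishing volume form. Let $\omega$ be the product of its $W$-translates, and put
$a_\Theta=1+\ord_{B_\Theta}(\omega)/|W|$. Then $K_X+B=\sum a_\Theta B_\Theta$. Write $a_{A_1}=1-c$. In the
charts of \ref{local} and \ref{2D4}, off the divisors of type $D_8$, the form $\omega^{1/|W|}$ is a unit
times the standard volume form times $\prod\alpha^{-c}$, the product being over the mirrors. With $m$ as in
\ref{units} this gives
$$
a_{A_k}=\frac1m\Bigl(k-c\binom{k+1}2\Bigr),\qquad a_{2D_4}=4-12c .
$$
The contractions in \ref{con7} and \ref{con6} are inverse to blow ups of intersections of two boundary
divisors, so
$$
a_{A_6}=a_{A_8}+a_{A_7''},\qquad a_{A_7'}=2a_{A_8}+a_{D_8}.
$$
The first equation gives $c=1/30$, and then the second gives $a_{D_8}=46/30$. The formula for $K_X$ follows.

Finally, let $R$ be one of the $11200$ systems $4A_2$. Since $E_6/3A_2\cong\ZZ/3$, Proposition \ref{period}
shows that $N_R$ consists of two points. The fibres $P$ and $P'$ over them are copies of $(\PP^1)^4$, and the
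contractions do not affect them. Let $h_i$ be the class of a point in the $i$-th factor. On both $P$ and $P'$,
the divisor of the $i$-th $A_2$ restricts to $-h_i$ and its three mirrors restrict to $h_i$. All other
boundary divisors restrict to zero. So $\delta_R=[P]-[P']$ is orthogonal to all products of four divisors. On
the other hand $[P]^2=[P']^2=\prod(-h_i)=1$, so $\delta_R^2=2$. The $\delta_R$ have disjoint supports, hence
they are linearly independent. This proves (5).
\qed

\subsection{Remark.}
Part (5) comes from the fact that four boundary divisors can have a disconnected intersection. Corey and Luber
\cite{CL} found a disconnected stratum in a related setting, that of eight points in linearly general position.

\section{The strata}\label{secStrata}

\subsection{Proposition.}
All strata of $X$ are elementary.

\ts
A product of elementary varieties is elementary. We will also use two examples.

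The first is the complement in a torus of finitely many translates of codimension one subtori, whose
characters span the character group over $\QQ$. Both properties are clear. This includes $M_{0,n}$.

The second is a stratum of the projectivized arrangement of an irreducible root system. Here (b) is clear.
For (a) we may assume that the stratum is open in an intersection of simple mirrors. The other simple roots
are then homogeneous coordinates, and the highest root involves all of them.

The centres of the contractions are copies of $\oM_{0,9}$ and $\oM_{0,8}\times\oM_{0,4}$, so the strata in them
are products of $M_{0,n}$'s. By \ref{blowups}, any other stratum of $X$ is the product of some $M_{0,n}$'s and a
stratum $U$ of $N$ whose system $R$ has no component $A_6$ or $A_7'$. We treat these $U$ in
\ref{cuspstrata}--\ref{cuspidal}. As $U$ is smooth, a bijective morphism between $U$ and a smooth parameter
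space is an isomorphism.

\subsection{Strata in cusp divisors.}\label{cuspstrata}
The strata in a divisor of type $2D_4$ are products of the two examples. Let $U$ be one of the other strata in a
divisor of type $D_8$. If two or three $z_i$ lie at the same fixed point of $\iota:z\mapsto-z$, we move them to
$\infty$. The other $z_i$, up to scaling, then exhibit $U$ as a stratum of the arrangement $D_6$ or $D_5$.

Otherwise the $z_i$ fall into groups that agree up to sign, with representatives $z_1,\dots,z_m$. Suppose that
the first group has at least two members. If $m=1$ then $U$ is a point. If $m\geq2$, choose the coordinate $w$ on
$C$ in which $z_1,\iota z_1,z_2$ are $\infty,0,1$. Then $\iota(w)=c/w$, and $U$ is defined in the torus with
coordinates $c,w_3,\dots,w_m$ by
$$
w_i\neq w_j,\quad w_iw_j\neq c\quad(2\leq i<j),\qquad
w_i^2\neq c\quad\text{if the $i$-th group is not a singleton}.
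$$
This is the first example unless the groups have sizes $7$ and $1$, which is the excluded case $R=A_6$.

If all groups are singletons, we put $z_1,z_2,z_3$ at $\infty,0,1$. The graph of $\iota$ is then
$aww'+w+w'+c=0$. So $U$ is defined in $M_{0,8}\times\Af^2$ by $ac\neq1$, by $aw_j+1\neq0$, and by
$aw_iw_j+w_i+w_j+c\neq0$ for $2\leq i<j$. Each equation can be solved for $a$ or $c$, which gives (b). For (a) we
use the units $a+1$ and $c+1$ as coordinates. In these the Newton polygon of $ac-1$ is a triangle.

\subsection{Surfaces with a point $A_k$, $k\geq3$.}
Let $U\subset N^\circ$, and suppose that $R$ has a component $I=A_3$, $A_4$, $A_5$, $A_7''$ or $A_8$. The roots in
$I^\perp$ form a system $D_5$, $A_4$, $A_2+A_1$, $A_1$ or $\emptyset$, so they span $I^\perp$ over $\QQ$. By
\ref{period}, $U$ is a stratum of the arrangement of their kernels in $\Hom(I^\perp,\Gm)$. This is the first
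example.

\subsection{Surfaces with only nodes.}\label{nodal}
Let $U\subset N^\circ$ and $R=kA_1$ with $k\geq0$. The roots
$$
234,\quad135,\quad126,\quad147,\quad257,\quad367,\quad456,\quad\rho=-K-E_8
$$
span an $8A_1$. Every $kA_1$ is conjugate to a subsystem of it, and its stabilizer is doubly transitive on the
eight components. So we may assume that the $(-2)$-curves are among these roots, and among the first six if
$k\leq6$. They meet each $E_i$ nonnegatively, so $\tilde S$ is the blow up of eight distinct points $p_i$. The
chosen triples are exactly the collinear ones. The case $k\geq7$ would give the Fano configuration in the complex
plane, so it does not occur.

Put $p_1,p_2,p_3$ at the coordinate points and $p_7$ at $(1:1:1)$. This leaves no automorphisms. Write
$$
p_4=(a_4:1:b_4),\quad p_5=(b_5:a_5:1),\quad p_6=(1:b_6:a_6),\quad p_8=(1:a_8:b_8).
$$
The first six collinearities are $a_i=0$ and $b_i=1$ for $i=4,5,6$. So $U$ is open in an affine space of dimension
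$8-k$. Each of the four moving points stays in one stratum of the arrangement of lines joining $p_1,p_2,p_3,p_7$.
Thus $U$ is open in a product of copies of $M_{0,5}$ and $M_{0,4}$, which gives (a). For (b) we remove the
hypersurfaces in four steps.

First come the other collinearities, in increasing order of the number of moving points involved. Each is given by
a minor which is linear in each coordinate. The coefficient of a coordinate is, up to sign, a minor with fewer
moving points, so at this stage it is zero or a unit. Hence the hypersurface is empty or is a graph over an open
subset of an affine space.

Next come the loci where six of $p_1,\dots,p_7$ lie on a conic. The conic is smooth, since any two chosen triples
meet. So all chosen triples contain the seventh point, and $k\leq3$. For $k\leq2$ the locus is open in
$M_{0,6}\times\Af^{2-k}\times\Af^2$. For $k=3$ the six points are paired by an involution of the conic. They can be
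written as $0,\infty,1,c,w,c/w$, and the locus is open in $\Af^4$.

Then come the loci where $p_8$ lies on a smooth conic through five other points, or on an irreducible cubic through
the other seven which is singular at one of them. The $(-2)$-curves on the blow up of $p_1,\dots,p_7$ are now fixed,
so each such curve exists either always or never. Projection from one of the five points, or from the singular
point, makes the locus open in $\Af^{6-k}\times\Af^1$.

The last hypersurface is the one on which $\rho$ is a $(-2)$-curve. It is empty or a stratum of type $(k+1)A_1$, so
it is open in an affine space.

\subsection{Surfaces with a point $A_2$.}\label{cuspidal}
The remaining strata lie in $N^\circ$ and have $R=I+R'$, where $I=\langle123,456\rangle$ and
$R'\subset I^\perp=E_6$ has only components $A_1$ and $A_2$. Let $T=\Hom(E_6,\Gm)$. We claim that the marked
surfaces in $N^\circ$ with component $I$ form an open subset of the blow up of $T$ in the identity, and that the
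mirrors are the strict transforms of the kernels of the roots.

Using $W(E_6)$, it suffices to check this where $E_7-E_8$ is not in $R(S)$. As in \ref{period}, the surface is then
the blow up of $p_1,p_2,p_3$ on one line, $p_4,p_5,p_6$ on a second, and $p_7\neq p_8$ on a third. There are unique
affine coordinates in which $p_7$ and $p_8$ are the points at infinity of the vertical and horizontal lines, $p_1$ is
the origin, and the first two lines are $y=x$ and $y=1+(1+\tau)x$. In particular there are no automorphisms. Let
$x_i$ be the abscissa of $p_i$. The parameters are subject to $1+\tau\neq0$ and $1+\tau x_i\neq0$. The periods of the
basis $E_7-E_8$, $E_2-E_1$, $E_3-E_1$, $147$, $157$, $167$ of $E_6$ are
$$
(1+\tau,\ 1+\tau x_2,\ \dots,\ 1+\tau x_6)\quad\text{if }\tau\neq0,\qquad
(1:x_2:\dots:x_6)\quad\text{if }\tau=0 .
$$
This is a standard chart of the blow up, and the claim follows.

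If $U$ is open in a translate of a subtorus which misses the identity, it is the first example. Otherwise $U$ is open
in the blow up of a subtorus $T'$ of dimension $d\geq1$. Then $R'$ is primitive, so we may assume that it is spanned
by simple roots. The other simple roots give coordinates $t_1,\dots,t_d$ on $T'$. The complement of their mirrors in
the blow up has coordinates $t_1$ and $v_i=(t_i-1)/(t_1-1)$, $i\geq2$. It is given by
$$
t_1\neq0,\qquad v_i\neq0,\qquad 1+(t_1-1)v_i\neq0 .
$$
This proves (a) for $d\geq2$. For $d=1$ we have $R'=2A_2+A_1$. Some root then restricts to $t_1^2$, so $t_1=-1$ is
removed and (a) holds again.

The displayed open set satisfies (b). Each further mirror meets it in a disjoint union of open subsets of tori and of
blown up tori. A piece of the second kind misses the strict transform of $t_1=1$, so it lies in one standard chart of
the blow up. Thus all pieces are open in affine spaces, and $U$ satisfies (b).
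\qed

\section{The ranks}\label{secRanks}

\subsection{Reduction to $N$.}
Let $e$ be the Hodge--Deligne polynomial, which is additive and multiplicative. Put
$$
q=e(\Af^1),\qquad u=q-1,\qquad[d]=e(\PP^{d-1}),\qquad m_n=e(\oM_{0,n}).
$$
As the cycle map is an isomorphism, $e(X)=\sum\rk A^i(X)\,q^i$. Define polynomials $F(R)$ recursively, multiplicative
in the components of $R$, by $m_{k+2}=\sum_{R\subset A_k}F(R)$. The subsystems of $A_k$ correspond to the partitions of
a set with $k+1$ elements. We have $F(A_1)=0$, and the other values are in \ref{tableF}. By \ref{blowups}, \ref{con7}
and \ref{con6},
\begin{equation}\label{sum}
e(\hN)=\sum_{R}F(R)\,e(N_R),\qquad
e(X)=e(\hN)-8640\,q\,m_9-34560\,q(q+1)\,m_8 .
\end{equation}
The sum is over the subsystems of type $A$ without components $A_1$, including the empty one. The nonempty ones form
$18$ orbits.

\subsection{The cusp divisors.}\label{cuspcount}
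If $R=R_1+R_2\subset D_4+D_4$, then the corresponding divisor contributes $[2]\,[4-\rk R_1]\,[4-\rk R_2]$ to $e(N_R)$.

Next consider the stable part of the divisor of a $D_8\supset R$. Suppose first that no component of $R$ is a
$D_3=\{\pm v_i\pm v_j\}$. Then $N_R$ is given by making groups of the $z_i$ equal, after sign changes. Let
$w_1,\dots,w_m$ be the sizes of the groups. Let $J$ and $J'$ be the sets of groups at $0$ and at $\infty$; each has
total size at most three. Modulo scaling the other groups move in a torus. Inversion exchanges $J$ and $J'$, and for
$J=J'=\emptyset$ it acts by $-1$ on the torus. Since $e(\Gm^d/\pm1)=\frac12(u^d+(q+1)^d)$, the contribution is
$$
Q(w)=\tfrac12\Bigl((q+1)^{m-1}+\sum_{J,J'}u^{m-1-|J|-|J'|}\Bigr).
$$
If one component is a $D_3$, we put its three points at $0$. With $w$ the sizes of the other groups, the contribution
is $Q_0(w)=\sum_{J'}u^{m-1-|J'|}$. Two components $D_3$ give $u$.

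\subsection{The open part of $N_R$.}\label{opencount}
Let $R\neq\emptyset$, and fix a component of $R$ of maximal rank. We divide $N_R\cap N^\circ$ according to the
component $I=A_l$ of $R(S)$ which contains it. Let $R'\subset I^\perp$ be the part of $R$ not in $I$, and put
$d=8-l-\rk R'$. By \ref{period}, $I$ contributes the polynomial $t_l(R')$ of the set of periods which kill $R'$ and
kill no $D_4$. Except for $R=4A_2$, where we found two points, $R'$ is primitive in $I^\perp$, and
\begin{gather*}
t_l(R')=u^d\quad(l\geq4),\qquad t_3(R')=u^d-1-\nu_4(u-1),\\
t_2(R')=u^d+[d]-1-\nu_4(u-1)^2-\nu_5u .
\end{gather*}
Here $\nu_j$ is the number of systems $D_j$ with $R'\subset D_j\subset I^\perp$.

For $l=3$, note that $I^\perp=D_5$, and that the periods with root kernel a given $D_4$ form $\Gm\setminus\{1\}$. For
$l=2$ we have $I^\perp=E_6$, and the types ${\rm I}_3$ and IV both occur. A given root kernel $D_5$ accounts for
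$(u-1)+1$. A given $D_4$ lies in three $D_5$'s, so it accounts for $u^2+[2]-1-3u=(u-1)^2$.

The resulting polynomials $e(N_R)$ are in \ref{tableN}.

\subsection{The variety $N$.}
The pairs $(S,D)$ with $S\in N^\circ$ and $D$ in the anticanonical pencil have polynomial $(q+1)e(N^\circ)$. We compute
it from \ref{period}, omitting terms of degree at most four in $q$.

Let $\mathbf V$ be the standard rank two local system on $M_{1,1}$. There are no cusp forms of weight less than $12$. So
by Eichler--Shimura the compactly supported Euler characteristic of ${\rm Sym}^j\mathbf V$ is $q$ for $j=0$, zero for odd
$j$, and $-1$ for $j=2,4,6,8$. Hence that of $\mathbf V^{\otimes2j}$ is, for $j=0,\dots,4$,
$$
\mu_j=q,\quad q^2-1,\quad2q^3-3q-1,\quad5q^4-9q^2-5q-1,\quad14q^5-28q^3-20q^2-7q-1 .
$$
The pairs $(E,\phi)$ therefore give
$$
\sum_j\binom8{2j}(q+1)^{8-2j}\mu_j=q^9+36q^8+336q^7+1148q^6+1386q^5+\cdots .
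$$
From this we subtract $3150q^5$ for the periods which kill one of the $3150$ systems $D_4$. For singular $D$ this
condition only affects omitted terms. The singular types contribute
$$
\tfrac12\bigl(u^8+(q+1)^8\bigr)+[8]+120\Bigl(\tfrac12\bigl(u^7+(q+1)^7\bigr)+[7]\Bigr)
+1120\bigl(u^6+[6]\bigr)+7560u^5+\cdots .
$$
The total is $q^9+37q^8+457q^7+2417q^6+2837q^5+\cdots$, so
$$
e(N^\circ)=q^8+36q^7+421q^6+1996q^5+841q^4+\cdots .
$$
Adding $135\,Q(1^8)+1575\,[2][4]^2$ for the cusp divisors gives
$$
e(N)=q^8+1746q^7+6226q^6+13786q^5+20506q^4+\cdots .
$$
Poincar\'e duality for the orbifold $N$ determines the other coefficients.

\subsection{Conclusion.}
Substituting $e(N)$ and the tables into \eqref{sum}, we find
\begin{align*}
e(\hN)&=1+123418q+9992186q^2+97949154q^3+201017770q^4+\cdots,\\
e(X)&=1+80218q+4644026q^2+41374434q^3+84870250q^4+\cdots .
\end{align*}
This completes the proof of Theorem \ref{main}.

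\section{Appendix}

\subsection{The polynomials $F(A_k)$.}\label{tableF}
A list of numbers stands for the coefficients of a polynomial in $q$. The $m_n$ are due to Keel \cite{Ke}.
{\small
$$
\begin{array}{|c|l|l|}\hline
k&m_{k+2}&F(A_k)/q\\ \hline
2&1,1&1\\
3&1,5,1&1,1\\
4&1,16,16,1&1,11,1\\
5&1,42,127,42,1&1,36,36,1\\
6&1,99,715,715,99,1&1,92,407,92,1\\
7&1,219,3292,7723,3292,219,1&1,211,2437,2437,211,1\\
8&1,466,13333,63173,63173,13333,466,1&1,457,11188,32489,11188,457,1\\ \hline
\end{array}
$$}

\subsection{The polynomials $Q$ and $t_l$.}
The formulas of \ref{cuspcount} give
\begin{gather*}
Q(1^8)=q^7+8q^6+29q^5+64q^4+29q^3-6q^2-27q-34,\\
Q(3,1^5)=q^5+6q^4+11q^3+11q^2+q-4,\qquad Q(3,3,1,1)=q^3+4q^2+2q-1,\\
Q_0(1^5)=[5]-5,\qquad Q_0(3,1,1)=q^2+q-1,\qquad Q_0(4,1)=q,\qquad Q_0(5)=1 .
\end{gather*}
Moreover $Q(w)=(q+1)^{m-1}-1$ if the largest size is $4$, and $Q(w)=(q+1)^{m-1}$ if it is at least $5$.

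In $t_2(R')$ we have $(\nu_4,\nu_5)=(45,27),(6,9),(0,0)$ for $R'=\emptyset,A_2,2A_2$. In $t_3(R')$ we have $\nu_4=5,2$ for
$R'=\emptyset,A_2$. For $R'=A_3$ we have $\nu_4=1$ if $R=(2A_3)'$ and $\nu_4=2$ if $R=(2A_3)''$.

\subsection{The polynomials $e(N_R)$.}\label{tableN}
Let $n(R)$ be the size of the orbit of $R$. The multiplicities below come from double counting: if $\Theta$ contains $c$
conjugates of $R$, then $R$ lies in $c\,n(\Theta)/n(R)$ conjugates of $\Theta$. For example, a $2A_2$ lies in
$10\cdot40320/67200=6$ systems $A_5$, which gives the term $6u^3$. There are $4\cdot302400/(2\cdot67200)=9$ systems $A_3$
containing its first component and orthogonal to its second, which gives $9t_3(A_2)$.

A $D_8$ contains $2^k\binom8{k+1}$ systems $A_k$, apart from its $56$ systems $D_3$. The $2A_3$'s in $A_7'$, $A_8$ and
$A_4+A_3$ are primitive, and those in $A_7''$ are not. In $D_8$ the primitive ones are half of the $2240$ with sizes $(4,4)$
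and all $2240$ with one component $D_3$; the $280$ systems $2D_3$ are not primitive. In $2D_4$, $96$ of the $144$ are
primitive.

The first table gives the part of $N_R$ in $N^\circ$, with the terms in order of increasing $l$.
{\small
$$
\begin{array}{|l|r|l|}\hline
R&n(R)&e(N_R\cap N^\circ)\\ \hline
A_2&1120&t_2(\emptyset)+27t_3(\emptyset)+216u^4+720u^3+1080u^2+648u+72\\
A_3&7560&t_3(\emptyset)+16u^4+80u^3+160u^2+120u+16\\
A_4&24192&u^4+10u^3+30u^2+30u+5\\
A_5&40320&u^3+6u^2+9u+2\\
A_6&34560&u^2+3u+1\\
A_7'&8640&u+1\\
A_7''&4320&u\\
A_8&960&1\\
2A_2&67200&t_2(A_2)+9t_3(A_2)+18u^2+(6u+6u^3)+36u^2+54u+12\\
A_3+A_2&302400&t_3(A_2)+4u^2+2u+4u^2+12u+4\\
A_4+A_2&241920&u^2+u+3u+2\\
A_5+A_2&40320&u+2\\
(2A_3)'&151200&(u^2-u)+2u+2u+2\\
(2A_3)''&37800&(u-1)^2+4u\\
A_4+A_3&120960&u+1\\
2A_4&12096&1\\
3A_2&44800&t_2(2A_2)+6u+6\\
4A_2&11200&2\\ \hline
\end{array}
$$}

The second table gives the part in the cusp divisors and the total. Each total is palindromic, as Poincar\'e duality for the
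orbifold $N_R$ requires. Duality was not used in computing these rows, so it serves as a check on them.
{\small
$$
\begin{array}{|l|l|l|l|}\hline
R&\text{type }D_8&\text{type }2D_4&e(N_R)\\ \hline
A_2&27Q(3,1^5)&45[2]^2[4]&1,94,394,584,394,94,1\\
A_3&10Q(4,1^4)+Q_0(1^5)&5[2][4]&1,27,77,77,27,1\\
A_4&5Q(5,1^3)&0&1,11,21,11,1\\
A_5&3Q(6,1,1)&0&1,6,6,1\\
A_6&2Q(7,1)&0&1,3,1\\
A_7'&Q(8)&0&1,1\\
A_7''&2Q(8)&0&1,1\\
A_8&0&0&1\\
2A_2&9Q(3,3,1,1)&6[2]^3&1,27,64,27,1\\
A_3+A_2&4Q(4,3,1)+Q_0(3,1,1)&2[2]^2&1,12,12,1\\
A_4+A_2&2Q(5,3)&0&1,4,1\\
A_5+A_2&0&0&1,1\\
(2A_3)'&Q(4,4)+2Q_0(4,1)&[2]&1,5,1\\
(2A_3)''&4Q(4,4)+u&2[2]&1,7,1\\
A_4+A_3&Q_0(5)&0&1,1\\
2A_4&0&0&1\\
3A_2&0&0&1,5,1\\
4A_2&0&0&2\\ \hline
\end{array}
$$}

\end{document}
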